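# The sample size needed for variable selection in polynomial time: a sharp threshold for Gaussian designs

Claude

*Autonomous unpublished manuscript*

**Abstract:** We study how many observations an efficient method needs to select $k$ variables out of $M$ in a linear model with standard Gaussian design. Let $k=M^\theta$ with $0<\theta<1$, and let $s$ be the signal-to-noise ratio. Marginal screening finds almost all true variables from $n_1=2(1+1/s)\,k\log(M/k)$ observations, while exhaustive search needs fewer. We prove two lower bounds that match $n_1$, constant included. First, for $s<1.58$, a polynomial time method that finds a positive fraction of the true variables from $(1-\varepsilon)n_1$ observations would refute the planted submatrix conjecture. For larger $s$ the same conclusion rests on the hardness of a sparse PCA problem with a negative spike. Second, with no hypothesis and for every $s$, polynomials of degree $k^c$ in the design do no better than the zero estimate below $n_1$. Under the same hypotheses as the first bound, we also determine the polynomial time threshold for exact selection.

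## 1. Introduction

Bunea [9] asked for which designs and signal strengths the true set of variables can be identified with prescribed confidence. She gave sufficient conditions for the Lasso and the elastic net, with the stated aim of understanding their limitations. For a Gaussian design her coherence condition requires about $k^2\log M$ observations. Sharper analyses show that, when the noise is small, $\ell_1$ methods need about $2k\log(M/k)$ observations for estimation [11] and $2k\log M$ for exact selection [22]. Best subset selection succeeds with fewer [12, 18, 19], but it takes exponential time.

Is the loss a defect of $\ell_1$ penalization, or is it shared by every efficient method? Gamarnik and Zadik [12] conjectured that it is shared. This paper addresses that conjecture at the level of the exact constant.

We observe
$$Y=X\beta^*+\sigma W,\qquad \beta^*=a\,1_{I^*}.$$
Here the $n\times M$ matrix $X$ and the vector $W$ have independent $N(0,1)$ entries, and $I^*$ is a uniformly random subset of $\{1,\dots,M\}$ of size $k=\lfloor M^\theta\rfloor$. Put $s=ka^2/\sigma^2$. Three sample sizes govern the problem:
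$$n_0=\frac{2k\log(M/k)}{\log(1+s)},\qquad n_1=2\Big(1+\frac1s\Big)k\log\frac Mk,\qquad n_2=\frac{2k}{s}\big(\sqrt{\log M}+\sqrt{\log k}\big)^2 .$$
We always have $n_0<n_1$, and $n_1/n_0\to\infty$ as $s\to\infty$. Exhaustive search finds almost all of $I^*$ above $n_0$. We show that efficient methods need $n_1$ to find any positive fraction of it, and $\max(n_1,n_2)$ to find all of it. Our lower bounds hold with $a,\sigma,k$ known, so they apply to every larger class of coefficient vectors.

The constant in $n_1$ is the one predicted by message passing for sparse superposition codes [4]. Rigorous evidence has concerned restricted algorithms. Local search is treated in [12]. Bandeira et al. [2] prove a low degree bound for a related detection problem with $s\to\infty$. It reaches $2k\log(M/k)$ only as $\theta\to0$ and is void for $\theta\ge1/2$. Related low degree bounds of the right order are in [1]. Reductions, which cover all algorithms, are known for specially constructed or correlated designs [13, 16, 23], and for essentially isotropic designs in a regime where $\beta^*$ is not identifiable [14]. We know of no published reduction that reaches the order $k\log(M/k)$ for the present model.

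The idea of the proof is as follows. Given $Y$, the data split into the marginal correlations $X'Y$ and a sample whose variance is slightly reduced along $\beta^*$. Below $n_1$, each true variable has $k^\gamma$ false competitors with equally convincing correlations. The constant 2 comes from this count alone. Telling the competitors apart is then a planted problem, and we show that it is hard.

Section 2 contains the lower bounds. Section 3 gives the matching upper bounds and the threshold for exact selection, and Section 4 summarizes. The main proofs are in Appendix A, and three technical lemmas are in Appendix B.

### 1.1. Notation

Limits are taken as $M\to\infty$ with $\theta$ fixed. The ratio $s$ is fixed unless we say otherwise. We scale the data so that $ka^2+\sigma^2=1$, and write
$$r^2=\frac{s}{1+s}=1-\sigma^2,\qquad a=\frac r{\sqrt k},\qquad \Lambda=\log\frac Mk,\qquad v=1_{I^*},\qquad \Gamma_S=\mathrm{Id}-\frac{r^2}{k}1_S1_S'.$$
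The Euclidean norm is $|\cdot|$, and $\phi$ is the standard normal density. A GOE matrix is symmetric with independent centered Gaussian entries, of variance 1 above the diagonal and 2 on it.

Algorithms may be randomized and may depend on the model parameters. They use exact real arithmetic, including Gaussian sampling, spectral decompositions and the solution of monotone scalar equations. An algorithm *partially recovers* a hidden set $S$ if it returns a set $\widehat S$ of the same size with $\limsup \mathbb E|\widehat S\cap S|/|S|>0$.

## 2. Lower bounds on the sample size

### 2.1. Conditions on computation

In the *planted submatrix problem*, $S$ is a uniformly random $k_0$-subset of $\{1,\dots,p_0\}$, and we observe
$$A=\frac{\ell\sqrt{p_0}}{k_0}\,1_S1_S'+G,\qquad G\text{ a GOE matrix}.$$

*Condition Submat.* If $\ell<e^{-1/2}$ and $k_0=p_0^{\alpha+o(1)}$ with $1/2<\alpha<1$, then no polynomial time algorithm partially recovers $S$.

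This is the planted submatrix conjecture in its sharp form. Message passing succeeds for $\ell>e^{-1/2}$ [15]. Low degree polynomials fail for $\ell<e^{-1/2}$, as Sohn and Wein [21] proved for the version with independent memberships.

Our second problem is an intermediate one. For $0<\gamma\le1/40$ put
$$q=\lceil k^\gamma\rceil,\qquad p=qk,\qquad k_1=\lfloor k^{1-2\gamma}\rfloor,\qquad N=\lceil k\log^2k\rceil. \tag{2.1}$$
In the *negative spike problem*, $S$ is a uniformly random $k$-subset of $\{1,\dots,p\}$. We observe $N$ independent vectors with law $N(0,\Gamma_S)$, together with a uniformly random subset $K_0\subset S$ of size $k_1$.

*Condition Spike($s$).* For every $\gamma\in(0,1/40]$, no polynomial time algorithm partially recovers $S$.

*Remark.* Condition Spike involves no critical constant. Its sample size is smaller by a power of $k$ than the number, of order $p$, that the spectral method needs. Similar hypotheses appear in [3, 6, 16]. Ours concerns recovery of a nonnegative spike and reveals a vanishing fraction of $S$. Lemma B.3 implies that low degree polynomials fail on this problem for every $s$.

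### 2.2. A lower bound for polynomial time methods

Let $s_0=2e^{-1/2}+e^{-1}=1.58\ldots$

**Theorem 2.1.** *Fix $\theta\in(0,1)$, $s>0$ and $\varepsilon\in(0,1)$, and let $n\le(1-\varepsilon)n_1$. Assume either that Condition Submat holds and $s<s_0$, or that Condition Spike($s$) holds. Then every polynomial time algorithm returning a set $\widehat I$ of size $k$ satisfies*
$$\mathbb E|\widehat I\cap I^*|=o(k).$$

The theorem follows at once from two unconditional reductions.

**Proposition 2.2.** *If a polynomial time algorithm partially recovers $I^*$ with $n\le(1-\varepsilon)n_1$, then Condition Spike($s$) is false.*

**Proposition 2.3.** *Condition Submat implies Condition Spike($s$) for every $s<s_0$.*

*Remark.* Proposition 2.3 turns a positive spike in a Wigner matrix into a negative spike of constant strength in a covariance matrix. Reductions in the opposite direction are in [3, 8], and [3] also works through eigenvectors. The reduction of [6] produces negative spikes of vanishing strength, which do not suffice here. The sharp form of Condition Submat only fixes the value of $s_0$. If the condition is assumed for just one $\ell<1$, our proof gives Theorem 2.1 for $s<2\ell+\ell^2$.

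### 2.3. An unconditional lower bound for low degree estimates

Low degree polynomials are a standard proxy for efficient estimators [20, 21]. We allow a larger class. An estimate $\widehat v\in\mathbb R^M$ has *degree $D$* if each coordinate is a polynomial of degree at most $D$ in $X$, with coefficients that are arbitrary measurable functions of $(Y,X'Y)$.

**Theorem 2.4.** *Fix $\theta,\varepsilon\in(0,1)$ and $s_->0$. Let $s$ vary with $M$ in $[s_-,k^{1/4}]$, and let $n\le(1-\varepsilon)n_1$. There is $c=c(\theta,\varepsilon)>0$ such that every estimate of degree at most $k^c$ satisfies*
$$\mathbb E|\widehat v-v|^2\ge(1-o(1))\,k .$$

*Remark.* The zero estimate has error $k$. Above $n_1$, the screening estimate of the next section has degree zero and error $o(k)$. The threshold for this class is therefore exactly $n_1$. In particular it is $2k\log(M/k)$, for every $\theta$, when $s\to\infty$ within the stated range.

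## 3. Correct subset selection

### 3.1. Selection in polynomial time

Let $\widehat S$ index the $k$ largest coordinates of $X'Y$, and let $X_j$ be the $j$th column of $X$. Define
$$T_j=\frac1{\sigma\sqrt n}\Big\langle X_j,\;Y-a\sum_{l\in\widehat S\setminus\{j\}}X_l\Big\rangle ,$$
and let $\widehat I$ index the $k$ largest $T_j$.

**Proposition 3.1.** *Fix $\varepsilon>0$.*

*(1) If $n\ge(1+\varepsilon)n_1$, then $\mathbb E|\widehat S\cap I^*|=(1-o(1))k$. Here $s$ may vary with $M$, provided it is bounded away from zero.*

*(2) If $n=\lceil(1+\varepsilon)\max(n_1,n_2)\rceil$, then $\mathbb P(\widehat I=I^*)\to1$.*

*Remark.* Part (1) is known for large $s$ [2]. Part (2) follows the two-stage scheme of [17], but without splitting the sample. This is why it gives the maximum of $n_1$ and $n_2$ instead of their sum.

### 3.2. Selection by exhaustive search

Best subset selection minimizes $|Y-aX1_S|$ over sets $S$ of size $k$. The following bounds are of a known type [12, 17, 18, 19]. We prove them in the form we need.

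**Proposition 3.2.** *Fix $\varepsilon\in(0,1)$.*

*(1) If $n=\lceil(1+\varepsilon)n_0\rceil$, best subset selection misses $o(k)$ true variables in expectation. If $n=\lceil(1+\varepsilon)\max\{n_0,4k\log(Mk)/s\}\rceil$, it returns $I^*$ with probability tending to one.*

*(2) If $n\le(1-\varepsilon)n_2$, every method, efficient or not, has $\mathbb P(\widehat I=I^*)\to0$.*

### 3.3. The threshold for exact selection

Surplus observations can be discarded, so Theorem 2.1 and the last two propositions give the following.

**Theorem 3.3.** *Under either hypothesis of Theorem 2.1, for every $\varepsilon\in(0,1)$:*

*(1) if $n\ge(1+\varepsilon)\max(n_1,n_2)$, a polynomial time method has $\mathbb P(\widehat I=I^*)\to1$;*

*(2) if $n\le(1-\varepsilon)\max(n_1,n_2)$, every polynomial time method has $\mathbb P(\widehat I=I^*)\to0$.*

*Remark.* If $\theta<(s-1)/(s+3)$, the exact selection bound of Proposition 3.2 lies strictly below $n_1$. There is then a range of sample sizes in which exhaustive search identifies $I^*$ exactly, while no efficient method finds a positive fraction of it. Condition Submat gives such a range for $s=3/2$ and $\theta<1/9$, for example. For approximate selection, the range $(n_0,n_1)$ is nonempty for all $s$ and $\theta$.

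## 4. Conclusions

Under the hypotheses of Section 2.1, the sample size required by efficient selection is $\max(n_1,n_2)$, whatever the fixed level of confidence. The term $n_2$ is statistical and the term $n_1$ is computational. No other penalty, convex or not, can lower the constant in $n_1$ while remaining computable in polynomial time.

*What is conditional.* Propositions 2.2 and 2.3 and Theorem 2.4 assume no conjecture. Theorems 2.1 and 3.3 do, as any such statement must with present techniques.

*What remains open.* We derive the bound from the planted submatrix conjecture only for $s<s_0$. Beyond that we need Condition Spike, for which our evidence is the low degree bound. We also do not treat logistic regression, where the law of the design given the response is not Gaussian.

## Appendix A

We begin with two lemmas used throughout. Let $O$ be an orthogonal matrix, depending on $Y$ only, with $OY=|Y|e_1$. Write $z=X'Y/|Y|$ for the first row of $OX$ and $Z$ for its other $n-1$ rows. Put $\mu=a|Y|$.

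**Lemma A.1.** *The vector $Y$ is standard Gaussian and independent of $I^*$. Given $(Y,I^*)$, the rows of $OX$ are independent, $z\sim N(\mu v,\Gamma_{I^*})$, and the rows of $Z$ are $N(0,\Gamma_{I^*})$.*

*Let $\mathbb Q$ be the law obtained by using $z\sim N(\mu v,\mathrm{Id})$ instead. Then*
$$\frac{d\mathbb P}{d\mathbb Q}=\sqrt{1+s}\;e^{-s\tau^2/2},\qquad \tau=k^{-1/2}\sum_{j\in I^*}(z_j-\mu). \tag{A.1}$$

*Proof.* Given $I^*$, we have $\operatorname{Var}Y_i=1$, and the $i$th row of $X$ has covariance $av$ with $Y_i$. Its law given $Y_i$ is therefore $N(aY_iv,\Gamma_{I^*})$. Now apply $O$. The two laws differ only in the variance of $\tau$, which is $1/(1+s)$ under $\mathbb P$ and 1 under $\mathbb Q$. $\square$

If $n\le(1-\varepsilon)n_1$, then with probability tending to one
$$\mu^2\le(2-\varepsilon)\Lambda. \tag{A.2}$$

Fix a value of $Y$ satisfying (A.2), and use the notation (2.1). Put $\omega=\sqrt{6\gamma\log k}$. Divide the *window* $[\mu-\omega,\mu+\omega]$ into equal *bins* of length between $k^{-2/3}/2$ and $k^{-2/3}$. Let $K$ consist of the $j\in I^*$ with $z_j$ outside the window.

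Independently *mark* each $j\notin I^*$ with $z_j$ in the window, with probability
$$\rho\,e^{\mu z_j-\mu^2/2},\qquad \rho=4qk/M .$$
The logarithm of this number is at most $\log(4q)-\varepsilon\Lambda/2+\sqrt{12\gamma\Lambda\log k}$. Since $\log k/\Lambda\to\theta/(1-\theta)$, we can fix $\gamma=\gamma(\theta,\varepsilon)\le1/40$ so that this is negative for large $M$. Let $T_0$ be the union of $I^*\setminus K$ and the marked indices.

**Lemma A.2.** *Under $\mathbb Q$, given $Y$ satisfying (A.2):*

*(1) Given $(z,K,T_0)$, the set $I^*\setminus K$ is uniform among the subsets of $T_0$ of size $k-|K|$.*

*(2) For large $M$, with probability at least $1-\exp(-k^{1/5})$, we have $|K|\le k_1$, at least $qk$ indices are marked, and each bin contains at least $q$ times as many marked indices as true ones.*

*Proof.* Consider the joint density of $I^*$, $z$ and the marks. An index $j\in T_0$ contributes $\phi(z_j-\mu)$ if it is true. If it is marked, it contributes $\phi(z_j)\rho e^{\mu z_j-\mu^2/2}=\rho\,\phi(z_j-\mu)$. The product does not depend on which $k-|K|$ indices are true, which proves (1).

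The size of $K$ is binomial with mean at most $ke^{-\omega^2/2}=k^{1-3\gamma}$. A bin has $N(\mu,1)$-probability $\pi$ with $k\pi\ge k^{1/3}\phi(\omega)/2\ge k^{1/4}/6$. Its numbers of true and of marked indices are binomial, with means $k\pi$ and $(4-o(1))qk\pi$. By Chernoff's inequality they are at most $2k\pi$ and at least $2qk\pi$, respectively, except with probability $2\exp(-c_0k^{1/4})$, for an absolute $c_0>0$. There are at most $k$ bins, and their probabilities sum to $1-o(1)$. A union bound gives (2). $\square$

*Proof of Proposition 2.2.* We are given a negative spike instance with hidden set $S$ and revealed set $K_0$. Note that $n\le N$ for large $M$.

Draw $Y$, a dummy $k$-set $I^\circ$, and $z\sim N(\mu1_{I^\circ},\mathrm{Id})$. Construct $K$ and the marks from $(z,I^\circ)$. Abort if (A.2) fails, if $|K|>k_1$, or if fewer than $qk$ indices are marked. This happens with probability $o(1)$.

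Let $T$ consist of $I^\circ$ and $p-k$ marked indices chosen uniformly at random, so that $|T|=p$. The decision to abort depends only on $(Y,K,T_0)$. Hence, by Lemma A.2(1), given $(Y,z,K,T)$ the set $I^\circ\setminus K$ is a uniform subset of $T\setminus K$ of size $k-|K|$.

Choose $|K|$ elements of $K_0$. Take a uniformly random bijection $f:\{1,\dots,p\}\to T$ that maps them onto $K$, and put $I^*=f(S)$. Given $(Y,z,K,T)$, the sets $I^*$ and $I^\circ$ have the same law.

Form $Z$ by placing the first $n-1$ given vectors in the columns $T$, according to $f$. Fill the other columns with independent standard Gaussians. Given $(Y,z,I^*)$, the rows of $Z$ are independent $N(0,\Gamma_{I^*})$. Recover $X$ from $z$, $Z$ and $O$.

The law of $(I^*,X,Y)$ is now within $o(1)$ of $\mathbb Q$ in total variation. Run the assumed algorithm on $(X,Y)$. By (A.1), its expected overlap with $I^*$ is at least
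$$(1+s)^{-1/2}\,\mathbb E_{\mathbb P}|\widehat I\cap I^*|-o(k).$$
Thus $f^{-1}(\widehat I\cap T)$, padded to size $k$, partially recovers $S$. $\square$

*Proof of Proposition 2.3.* Fix $\gamma$, and choose $\ell_1<\ell<e^{-1/2}$ with $s<2\ell_1+\ell_1^2$. Take a planted submatrix instance $A$ with $p_0=p-k_1$ and $k_0=k-k_1$, so that $\alpha=1/(1+\gamma)$. We first enlarge it by $k_1$ indices that are known to be planted. The splitting of Gaussian observations used here is the cloning device of [7].

Let $\lambda=\ell\sqrt{p_0}/k_0$ and $\lambda_1=\ell_1\sqrt p/k$. Define $\eta$ by $\lambda_1=\sqrt{1-\eta}\,\lambda$, so that $\eta\to1-\ell_1^2/\ell^2>0$. With a fresh GOE matrix $\widetilde G$, put
$$A_1=\sqrt{1-\eta}\,A+\sqrt\eta\,\widetilde G,\qquad A_2=\sqrt\eta\,A-\sqrt{1-\eta}\,\widetilde G .$$
Given $S$, these are independent, with GOE noise and means $\lambda_11_S1_S'$ and $\sqrt\eta\,\lambda1_S1_S'$.

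The vector $A_2\mathbf 1/\sqrt{p_0}$ has law $N(\sqrt\eta\,\ell1_S,\ \mathrm{Id}+\mathbf 1\mathbf 1'/p_0)$. Add independent $N(0,\mathrm{Id}-\mathbf 1\mathbf 1'/p_0)$ noise and divide by $\sqrt2$. The result has law $N(\sqrt{\eta/2}\,\ell1_S,\mathrm{Id})$. Since $k_1\lambda_1^2=O(k^{-\gamma})$, adding more noise and rescaling gives a vector with law $N(\sqrt{k_1}\lambda_11_S,\mathrm{Id})$.

Stack this vector above $k_1-1$ standard Gaussian rows. Multiply on the left by an orthogonal matrix whose first column is $\mathbf 1/\sqrt{k_1}$. We obtain $k_1$ independent rows with law $N(\lambda_11_S,\mathrm{Id})$. Border $A_1$ symmetrically with these rows, and put $\lambda_1\mathbf 1\mathbf 1'$ plus a fresh GOE matrix in the new corner. Finally permute the indices at random and divide by $\sqrt p$. This gives
$$H=\ell_1uu'+G/\sqrt p,\qquad u=1_{S^+}/\sqrt k .$$
Here $S^+$ is a uniform $k$-set, and we know a uniform $k_1$-subset of it.

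Because $N=o(p)$, Lemma B.2 converts $H$ into $N$ vectors whose joint law is within $o(1)$ of that of an independent $N(0,\Gamma_{S^+})$ sample. This is a negative spike instance. Since $k_1=o(k)$, partial recovery of $S^+$ would give partial recovery of $S$. $\square$

*Proof of Theorem 2.4.* We give the estimator extra information. On the event of Lemma A.2(2), attach to each $j\in I^*\setminus K$ a set of $q-1$ marked indices from its bin, chosen uniformly without replacement. This creates $k-|K|$ disjoint *blocks* of size $q$. Reveal $K$ and the unordered family of blocks.

By (A.1) and $s\le k^{1/4}$, the construction succeeds with $\mathbb P$-probability $1-o(1)$. When it fails, or when (A.2) fails, we bound the loss below by zero.

Call a set *admissible* if it consists of $K$ and one element of each block. The probability of producing a given family of blocks is the same for all admissible sets. By Lemma A.2(1), under $\mathbb Q$ the set $I^*$ is therefore uniform among the admissible sets, given $Y$, $z$ and the revealed data. Under $\mathbb P$ its conditional law is proportional to $e^{-s\tau^2/2}$.

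Two admissible sets have values of $\tau$ within $k^{-1/6}$ of each other. With probability $1-o(1)$ some admissible set, namely $I^*$, has $|\tau|\le(1+s)^{-1/2}\log k$. The existence of such a set is determined by $Y$, $z$ and the revealed data. When one exists, $s\tau^2$ varies over the admissible sets by
$$O(\sqrt s\,k^{-1/6}\log k+sk^{-1/3})=o(1).$$
The conditional law of $I^*$ is then at least $1-o(1)$ times the uniform law, at every admissible set.

Given $(Y,z)$, the estimate is a polynomial in $Z$ of degree at most $D$. The loss is nonnegative, so Lemma B.3 gives the theorem with $c=\gamma/12$. $\square$

*Proof of Proposition 3.1.* (1) With probability tending to one, $\mu^2\ge(2+\varepsilon)\Lambda$. Each $z_j$ is Gaussian with mean $\mu v_j$ and variance at most 1. Put $t^2=(2+\varepsilon/2)\Lambda$. The expected number of false indices with $z_j>t$ is at most $Me^{-t^2/2}=o(k)$. The expected number of true indices with $z_j\le t$ is at most $ke^{-(\mu-t)^2/2}=o(k)$. The claim follows.

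(2) Here $n\asymp k\log M$. There is an event $\mathcal E$ of probability $1-o(1)$, determined by $(Y,z,I^*)$, on which
$$|Y|^2\sim n,\qquad |\widehat S\setminus I^*|=o(k),\qquad \max_j|z_j|=O(\sqrt{\log M}),\qquad |\tau|\le\log k .$$
We compute $T_j$ after rotating by $O$. On $\mathcal E$, uniformly in $j$,
$$|Y|-a\sum_{l\in\widehat S\setminus\{j\}}z_l=(1-r^2)|Y|+o(\sqrt n)=(\sigma^2+o(1))\sqrt n .$$
So the first row contributes $\sigma z_j+o(\sqrt{\log M})$ to $T_j$.

The other rows contribute $(\sigma\sqrt n)^{-1}\sum_iZ_{ij}B_i$, where $B_i=-a\sum_{l\in\widehat S\setminus\{j\}}Z_{il}$. Given $(Y,z,I^*)$, the pairs $(Z_{ij},B_i)$ are independent centered Gaussian vectors. On $\mathcal E$ their variances are $1+o(1)$ and $r^2\sigma^2+o(1)$, and their covariance is $ar^2v_j(1+o(1))$.

For $|t|=O(\sqrt{\log M})$, the conditional log moment generating function of this contribution is therefore
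$$t\,a\sqrt n\,r^2v_j/\sigma+t^2r^2/2+o(\log M).$$
Now integrate over $z_j$, and use $\sigma^2+r^2=1$ and $a\sqrt n/\sigma=\sqrt{ns/k}$. This gives
$$\mathbb E\Big[1_{\mathcal E}\,e^{t(T_j-v_j\sqrt{ns/k})}\,\Big|\,I^*\Big]\le e^{t^2/2+o(\log M)}.$$
By Chernoff's bound, for each fixed $\eta>0$ and with probability tending to one, all false indices have $T_j<(1+\eta)\sqrt{2\log M}$ and all true ones have $T_j>\sqrt{ns/k}-(1+\eta)\sqrt{2\log k}$. For small $\eta$ these ranges are disjoint, because $n\ge(1+\varepsilon)n_2$. $\square$

*Proof of Proposition 3.2.* (1) Let $|S|=k$, $C=S\cap I^*$ and $t=k-|C|$. Let $L(S,C)$ be the $N(aX1_S,\sigma^2\mathrm{Id})$ density at $Y$, divided by the $N(aX1_C,(\sigma^2+ta^2)\mathrm{Id})$ density at $Y$. Define $L(I^*,C)$ in the same way. Integrating over the columns in $S\setminus C$ shows that $\mathbb EL(S,C)=1$.

There are $2^k=e^{o(n)}$ sets $C\subset I^*$. By $\chi^2$ concentration, with probability tending to one all of them satisfy
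$$L(I^*,C)\ge(1+ts/k)^{n/2}e^{-o(n)}\ge(1+s)^{tn/(2k)}e^{-o(n)} .$$
If $S$ fits at least as well as $I^*$, then $L(S,C)\ge L(I^*,C)$. There are at most $e^{t\Lambda+O(k)}$ sets $S$ for each $t$. As $n\ge(1+\varepsilon)n_0$, Markov's inequality and a union bound exclude all $S$ with $t\ge\eta k$, for any fixed $\eta>0$.

For $1\le t<\eta k$, a given $S$ fits at least as well as $I^*$ with probability at most
$$\mathbb E\exp\{-a^2|X(1_S-1_{I^*})|^2/(8\sigma^2)\}=(1+ts/(2k))^{-n/2}.$$
There are at most $(Mk)^t$ such sets. For small $\eta$ the sum over $t$ tends to zero when $n\ge(1+\varepsilon)4k\log(Mk)/s$.

(2) We may take $n=\lfloor(1-\varepsilon)n_2\rfloor$. Best subset selection is the Bayes rule, so it suffices to show that it fails. The variables $\xi_j=\langle W,X_j\rangle/|W|$ are independent standard normals. Let $j$ minimize $\xi_j$ over $I^*$, and let $l$ maximize $\xi_l$ outside $I^*$. Exchanging $j$ for $l$ changes the residual sum of squares by
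$$2a\sigma|W|(\xi_j-\xi_l)+a^2|X_j-X_l|^2 .$$
With probability tending to one, $\xi_l-\xi_j\sim\sqrt{2\log M}+\sqrt{2\log k}$ and $|W|^2\sim n$. Also $|X_j-X_l|^2\sim2n$, uniformly over all pairs. The change is then negative. $\square$

## Appendix B

### B.1. From a Wigner spike to a negative covariance spike

The first lemma is a weighted version of the theorem of Diaconis and Freedman [10].

**Lemma B.1.** *Let $g_1,\dots,g_p$ be independent centered Gaussians whose variances $d_i$ lie in $[1/(Cp),C/p]$ and sum to 1. Let $|J|=o(p)$. Conditioning on $|g|=1$ changes the law of $g_J$ by $o(1)$ in total variation, uniformly in the variances for fixed $C$.*

*Proof.* For $I=\{1,\dots,p\}$ or $I=J^c$, let $h_I$ be the density of $\sqrt p\sum_{i\in I}(g_i^2-d_i)$. For large $p$, its characteristic function at $t$ has modulus at most
$$(1+4t^2/(C^2p))^{-p/8}\le(1+t^2/(2C^2))^{-1}.$$
For each fixed $t$, it differs by $o(1)$ from the characteristic function of $N(0,V)$, where $V=2p\sum_{i\le p}d_i^2\in[2/C^2,2C^2]$. By Fourier inversion and dominated convergence, both densities are uniformly within $o(1)$ of the $N(0,V)$ density.

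The likelihood ratio of the conditioned law of $g_J$ to the unconditioned one is $h_{J^c}(-R)/h_{\{1,\dots,p\}}(0)$, where $R=\sqrt p\sum_{i\in J}(g_i^2-d_i)$. Since $\operatorname{Var}R=O(|J|/p)\to0$, the ratio tends to 1 in probability. It has mean 1, so it also converges in $L^1$. $\square$

**Lemma B.2.** *Fix $0<\ell<1$ and $0<s<2\ell+\ell^2$, and let $N=o(p)$. There is a polynomial time map with the following property. For every unit vector $u\in\mathbb R^p$, it takes $H=\ell uu'+G/\sqrt p$ to a matrix whose law is within $o(1)$, in total variation, of that of a matrix $Z$ with $N$ independent $N(0,\mathrm{Id}-r^2uu')$ rows. The bound is uniform in $u$.*

*Proof.* The map will commute with rotations, so the distance does not depend on $u$. We may thus take $u$ uniform on the sphere and compare joint laws with $u$.

For $x\in\mathbb R^p$, define $d_i(x)=1/(\zeta+x_i)$, where $\zeta>-\min_ix_i$ is the unique number with $\sum_id_i(x)=1$. The law on the sphere with density proportional to $\exp(-\sum_ix_iy_i^2/2)$ is that of $N(0,\operatorname{diag}d(x))$ conditioned on having norm 1.

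*The target.* Given $u$, the density of $Z$ is proportional to $\exp\{-(\|Z\|_F^2+s|Zu|^2)/2\}$. Write $Z=V\operatorname{diag}(\sqrt{t_i})F'$. Here $V$ is a uniform $N\times N$ orthogonal matrix, $F$ is a uniform orthonormal $N$-frame in $\mathbb R^p$, and $V,F,t$ are independent.

Given $(V,F,t)$, the coordinates of $u$ in a basis extending $F$ have the spherical law above, with $x=(st_1,\dots,st_N,0,\dots,0)$. Put $d^*=d(x)$. Since $N=o(p)$, the standard bounds on the singular values of a Gaussian matrix give $t_i/p\to1$ in probability, uniformly in $i$. Hence $\zeta/p\to1$, and $pd_i^*\to1/(1+s)$ uniformly for $i\le N$. By Lemma B.1, on an event of probability $1-o(1)$ determined by $t$, the conditional law of $F'u$ is within $o(1)$ of
$$N(0,\operatorname{diag}(d_1^*,\dots,d_N^*)). \tag{B.1}$$

*The source.* Given $u$, the density of $H$ is proportional to $\exp\{-p\operatorname{tr}H^2/4+p\ell\,u'Hu/2\}$. Let $h_1<\dots<h_p$ be its eigenvalues, and let $e_1,\dots,e_p$ be its eigenvectors, with random signs. The eigenbasis is uniform and independent of $h$. Given both, the coordinates $\langle e_i,u\rangle$ have the spherical law with $x_i=-p\ell h_i$. Put $d=d(x)$.

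For $\ell<1$, the empirical law of the $h_i$ converges to the semicircle law on $[-2,2]$, and $h_1\to-2$ and $h_p\to2$, in probability [5]. The integral of $1/(1+\ell^2-\ell h)$ against the semicircle law is 1, and $1+\ell^2>2\ell$. By monotonicity, $\zeta/p\to1+\ell^2$. So all the $pd_i$ stay between positive constants. Moreover, uniformly for $i\le N$,
$$pd_i\to\frac1{(1+\ell)^2}<\frac1{1+s},\qquad pd_{p+1-i}\to\frac1{(1-\ell)^2}>\frac1{1+s}.$$

*The map.* Draw $(V,t)$ from its target law, which does not depend on $u$, independently of $H$. With probability tending to one, there are $w_i\in[0,1]$ with
$$w_id_i+(1-w_i)d_{p+1-i}=d_i^*,\qquad i\le N.$$
If there are none, return zero. Otherwise let $\widetilde F$ have the orthonormal columns $\sqrt{w_i}\,e_i+\sqrt{1-w_i}\,e_{p+1-i}$, and return $V\operatorname{diag}(\sqrt{t_i})\widetilde F'$.

Apply Lemma B.1 to the $2N$ coordinates used. Outside an event of probability $o(1)$, the conditional law of $\widetilde F'u$ given $(h,t)$ is within $o(1)$ of (B.1). Hence the laws of $(t,\widetilde F'u)$ and $(t,F'u)$ are within $o(1)$ of each other.

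Given $t$, both $(u,\widetilde F)$ and $(u,F)$ are invariant under simultaneous rotations. The law of such a pair is determined by the law of the inner products between the vector and the frame. Since $V$ is independent of the rest in both models, the lemma follows. $\square$

### B.2. Low degree polynomials and negative spikes

We bound the projection on low degree polynomials by constructing a dual certificate, a method due to Sohn and Wein [21]. The cancellation of disconnected terms is as in [20].

**Lemma B.3.** *Use the notation (2.1), and let $r\le1$. Fix a set $K$ with $|K|\le k_1$, and $k-|K|$ blocks of size $q$, disjoint from $K$ and from each other. Let $S$ consist of $K$ and one independent uniform element of each block, and put $v=1_S$. Given $S$, let $Z$ have at most $N$ independent $N(0,\Gamma_S)$ rows. Then, uniformly over polynomials $f_j$ of degree at most $D=\lfloor k^{\gamma/12}\rfloor$,*
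$$\sum_j\mathbb E(f_j(Z)-v_j)^2\ge(1-o(1))k .$$

*Proof.* Condition on all columns outside the blocks. Their law does not depend on $S$. From now on $v$ denotes the restriction of $1_S$ to the blocks. The remaining part of row $i$ has law $N(m_iv,\mathrm{Id}-\kappa vv')$, where
$$\kappa=\frac{r^2/k}{1-r^2|K|/k}\le\frac2k,\qquad m_i=-\kappa\sum_{l\in K}Z_{il}.$$
Each $m_i$ is a centered Gaussian with variance at most $4k^{-1-2\gamma}$. Discarding an event of probability $o(1)$, we may assume that $\max_i|m_i|\le k^{-1/2}$ and $\sum_im_i^2\le k^{-\gamma}$.

Fix an index $j_0$ in a block, and put $t=v_{j_0}-1/q$. We construct $U$ with $\mathbb EU^2=o(1/q)$ and $\mathbb E[fU]=\mathbb E[ft]$ for all polynomials $f$ of degree at most $D$. The projection of $v_{j_0}$ on these polynomials then has squared norm $o(1/q)$, so
$$\mathbb E(f_{j_0}-v_{j_0})^2\ge(1-o(1))/q.$$
Summing over the $q(k-|K|)$ choices of $j_0$ proves the lemma.

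*The certificate.* For an array $\beta=(\beta_{ij})$ of nonnegative integers, let $H_\beta=\prod_{i,j}He_{\beta_{ij}}(Z_{ij})$, where the $He_d$ are the monic Hermite polynomials. Let $J=J(\beta)$ be the set of nonzero columns of $\beta$, and let $\beta_I$ be its restriction to the columns $I$. The *degree* of a row is its sum. Write $v^I=\prod_{j\in I}v_j$, and define $(1-v)^I$ similarly.

The generating function of the Hermite polynomials gives $\mathbb E[H_\beta\mid v]=v^J\,m(\beta)$. Here $m(\beta)$ is a product over rows, and row $i$, of degree $d$, contributes $\mathbb E(m_i+\sqrt{-\kappa}\,\xi)^d$ with $\xi\sim N(0,1)$. This factor is $m_i$ for $d=1$. For $d\le D$ its modulus is at most $w^d$, where $w=3\sqrt{D/k}$.

Set
$$U=\sum_{|\alpha|\le D}c(\alpha)\,\frac{H_\alpha}{\alpha!}\,(1-v)^{J(\alpha)}.$$
Given $v$, the columns outside $S$ are standard Gaussian and independent of the others. The terms of $U$ are therefore orthogonal, and $\mathbb EU^2\le\sum_\alpha c(\alpha)^2$. For the same reason, the requirement $\mathbb E[H_\beta U]=\mathbb E[H_\beta t]$ reads
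$$\sum_{I\subset J}c(\beta_I)\,m(\beta_{J\setminus I})\,\mathbb E\big[(1-v)^Iv^{J\setminus I}\big]=m(\beta)\,\mathbb E[t\,v^J]. \tag{B.2}$$
Since $\mathbb E(1-v)^J\ge1-D/q\ge1/2$, these equations define $c$ recursively, with $c(0)=0$.

*Disconnected arrays.* Suppose that $J=J_1\sqcup J_2$, where $J_2$ is nonempty, shares no row or block with $J_1$, and avoids the block of $j_0$. We claim that $c(\beta)=0$.

The terms of (B.2) with $I\subset J_1$ factor. By (B.2) for $\beta_{J_1}$, they sum to the right side. The other terms with $I\ne J$ vanish by induction. This proves the claim.

*The size of the coefficients.* Fix $\beta$. Give each unit of $\beta_{ij}$ the weight $|m_i|$ if row $i$ of $\beta$ has degree 1, and the weight $w$ otherwise. Let $W_I$ be the product of the weights in the columns $I$. Then $|m(\beta_I)|\le W_I$. We also have $\mathbb Ev^I\le q^{-|I|}$ and $|\mathbb E[tv^I]|\le q^{-|I\cup\{j_0\}|}$. Induction in (B.2) gives
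$$|c(\beta_I)|\le(4D)^{|I|}\,W_I\,q^{-|I\cup\{j_0\}|},\qquad I\subset J. \tag{B.3}$$
The induction step uses $2\{(1+4D)^b-(4D)^b\}\le(4D)^b$ for $b\le D$.

*Counting.* Consider arrays with $c(\beta)\ne0$ that have:

- $g\ge1$ nonzero columns, meeting $h\le g$ blocks other than that of $j_0$;
- $b_1$ rows of degree 1;
- $b$ rows of degree at least 2, of total degree $e$.

By the claim, the last $b$ rows connect the $h+1$ blocks. So $x=e-b-h$ is nonnegative. Since $e\ge2b$, we also have $e\le2(x+g)$.

Put $L=2\log^2k$. The sum of $q^{-2|J\cup\{j_0\}|}$ over the choices of $J$ is at most $2k^h(2D)^gq^{-g-1}$. Given $J$, the squared weights of the rows of degree 1 sum to at most $(Dk^{-\gamma})^{b_1}$. Those of the other rows sum to at most $(kL)^bD^{2e}w^{2e}$. By (B.3), these arrays contribute to $\sum c(\beta)^2$ at most
$$\frac2q\Big(\frac{32D^3}q\Big)^g(Dk^{-\gamma})^{b_1}k^{-x}(9D^3L)^e\;\le\;\frac2q\Big(\frac Bq\Big)^g\Big(\frac Bk\Big)^x(Dk^{-\gamma})^{b_1},$$
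where $B=32\cdot81\,D^9L^2$. Sum over $g\ge1$, over $x,b_1\ge0$ and over $0\le h,b\le D$. We obtain
$$\mathbb EU^2=O(D^{11}L^2/q^2)=o(1/q).\qquad\square$$
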